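\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newcommand{\GA}{{\rm GA}}
\newcommand{\EA}{{\rm EA}}
\newcommand{\SA}{{\rm SA}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\Cr}{{\rm Cr}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}

\title{Normal generation in families of polynomial automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

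\begin{document}
\maketitle

\begin{abstract}
A special polynomial automorphism of $\A^n$ is normally co-tame if its normal closure contains the special linear group. For every $n\geq3$, over an algebraically closed field of characteristic zero, we determine exactly which sets can occur as the normally co-tame locus of a polynomial family with algebraic coefficients: they are the recursively enumerable unions of constructible sets defined over a number field. The families can be taken to be tame, and off the locus their members generate proper normal subgroups even in the Cremona group. For instance, there is a one-parameter family that is normally co-tame precisely at the algebraic values of the parameter, and another for which the property is undecidable at integer values.
\end{abstract}

\section{Introduction}
Let $\K$ be an algebraically closed field of characteristic zero. We are concerned with normal subgroups of the following groups, each contained in the next:
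\begin{itemize}
\item The special linear group $\SL_n(\K)$;
\item The group $\EA_n(\K)$ generated by the elementary automorphisms, which consists of all tame automorphisms of Jacobian determinant one;
\item The group $\SA_n(\K)$ of all polynomial automorphisms of $\A^n$ of Jacobian determinant one;
\item The Cremona group $\Cr_n(\K)$ of birational self-maps of $\A^n$.
\end{itemize}

Danilov \cite{Danilov} proved that $\SA_2(\K)$ is not simple. Furter and Lamy \cite{FL} then asked which single elements generate proper normal subgroups. Call an automorphism {\em $m$-triangular} if it is a product of affine automorphisms and $m$ triangular ones. They found that a nontrivial $4$-triangular element always normally generates $\SA_2(\K)$, while for $m\geq 7$ a generic $m$-triangular element does not. Actions on hyperbolic spaces have since produced proper normal subgroups of $\Cr_2(\K)$ \cite{CL,CGL}, of $\SA_2$ over every field \cite{MO}, and of $\EA_3(\K)$ \cite{LP}. Blanc, Lamy and Zimmermann \cite{BLZ} showed that $\Cr_n(\IC)$ is not simple for $n\geq3$, but their quotients kill $\EA_n(\IC)$.

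In higher dimensions it is natural to measure a normal subgroup against $\SL_n(\K)$, as in the work of Maubach and Poloni \cite{MP}. The following terminology is due to Lewis \cite{Lewis}.

\begin{definition}
An element of $\SA_n(\K)$ is {\em normally co-tame} if its normal closure in $\SA_n(\K)$ contains $\SL_n(\K)$.
\end{definition}

Lewis sought criteria for this property. He proved that, in every dimension, it holds for all nontrivial $4$-triangular elements and for certain exponential automorphisms. Blanc \cite{Blanc} showed that every nontrivial {\em closed} normal subgroup contains $\SL_n(\K)$. These results, and the genericity statement of Furter and Lamy, might suggest that among automorphisms of a fixed shape the property is governed by algebraic conditions on the coefficients. We will see that this is as far from the truth as possible.

\begin{definition}
A {\em family} with $r$ parameters is an element $\phi\in\SA_n(L[t_1,\ldots,t_r])$, where $L\subset\K$ is a number field. Its {\em locus} is the set of $t\in\K^r$ for which $\phi_t$ is normally co-tame.

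A set $Z\subset\K^r$ is {\em enumerable} if, for some number field $L\subset \K$, an algorithm lists tuples $(f_{i,1},\ldots,f_{i,l_i};g_i)$ of polynomials over $L$ such that
$$Z=\bigcup_i\{t: f_{i,1}(t)=\cdots=f_{i,l_i}(t)=0,\ g_i(t)\neq0\}.$$
\end{definition}

Searching through all products of conjugates shows that a locus is enumerable. There is no other restriction.

\begin{theorem}[Main Theorem]\label{thm:intro}
Let $n\geq3$ and $r\geq 1$. A subset of $\K^r$ is the locus of a family in $\SA_n$ if and only if it is enumerable. Moreover, every enumerable set $Z$ is the locus of a tame family $\phi$ with the following properties.
\begin{enumerate}[(i)]
\item If $t\in Z$, then $\phi_t$ normally generates $\EA_n(\K)$.
\item If $t\notin Z$, then the normal closure of $\phi_t$ in $\Cr_n(\K)$ meets $\PGL_{n+1}(\K)$ trivially.
\end{enumerate}
\end{theorem}

The members of a tame family have bounded degree and a bounded number of triangular factors. Taking $Z$ to be an undecidable recursively enumerable set of integers, we obtain a counterpart to Lewis's theorem.

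\begin{corollary}
For each $n\geq3$ there are $m$ and $e$ such that no algorithm decides whether an $m$-triangular element of $\SA_n(\overline\IQ)$ of degree at most $e$ is normally co-tame.
\end{corollary}

The proof has a geometric half and an algebraic half. In Section \ref{sec:Cr} we construct tame automorphisms that satisfy no unexpected relations, even in the Cremona group. In Section \ref{sec:main} we encode an enumerable set by finitely many relations among such automorphisms, and then compress these into a single relation. The compression is the main new device. It uses a root of unity to make one relation break into three, and then a large group of translations to make one of the three break into arbitrarily many.

Several ingredients have earlier sources. Siu's inequality is used to compare degrees in \cite{Dang,Xie}, and Lemma \ref{lem:fermat} is of Mason--Stothers type. Our verification of the projection axioms of \cite{BBF} follows the approach to projections in \cite{Sisto}. The encoding uses Higman's embedding theorem \cite{Higman}, in the spirit of Ziegler's work on recursively enumerable systems of implications \cite{Ziegler}, together with Mihailova's fibre product \cite{Mihailova}.

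\section{Preliminaries}
From now on $n\geq3$. Products of maps are compositions, and $[f,g]=fgf^{-1}g^{-1}$. We often write $x,y,z$ for $x_1,x_2,x_3$, and omit the remaining coordinates when they are fixed. For $P\in\K[x,y]$ and $c\in\K$, put
$$\epsilon(P)=(x,y,z+P),\qquad\theta(c)=(x+c,y,z).$$
The first lemma is essentially in \cite{Lewis}.

\begin{lemma}\label{lem:elementary}
If $P\neq0$, then $\epsilon(P)$ normally generates $\EA_n(\K)$. Hence an element of $\SA_n(\K)$ is normally co-tame if and only if its normal closure contains $\epsilon(1)$.
\end{lemma}
\begin{proof}
Commutators with translations replace $P$ by its finite differences, and so lead to a nontrivial translation. Conjugation by $\SL_n(\K)$ then gives all translations. The difference operator in any one variable is surjective on polynomials, so every elementary automorphism is a commutator of an elementary automorphism and a translation. For the last statement, note that $\epsilon(x)\in\SL_n(\K)$.
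\end{proof}

The next observation allows one relation to do the work of two. We say that $v$ is {\em $\rho$-recoverable} if $[v,\rho]=\rho^{-1}v\rho$. If $v$ lies in an additive one-parameter group on which conjugation by $\rho$ is multiplication by a primitive sixth root of unity $\omega$, then $v$ is $\rho$-recoverable, because $1-\omega=\omega^{-1}$.

\begin{lemma}\label{lem:split}
In any group, suppose that $v$ and $v'$ are $\rho$-recoverable and that $s$ and $u$ commute with $\rho$. If $svs^{-1}u=v'$, then $svs^{-1}=v'$ and $u=1$.
\end{lemma}
\begin{proof}
Taking commutators with $\rho$ gives $s[v,\rho]s^{-1}=[v',\rho]$. This says $\rho^{-1}svs^{-1}\rho=\rho^{-1}v'\rho$.
\end{proof}

\begin{lemma}\label{lem:higman}
For each $l$ there are integers $p\geq l$ and $q$ with the following property. Let $(u_i,v_i)$ be a recursive sequence of pairs of words in $X_1,\ldots,X_l$. Then there is a group $Q=\langle X_1,\ldots,X_p\mid R_1,\ldots,R_q\rangle$ such that:
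\begin{enumerate}[(a)]
\item In $Q$, each $v_i$ is a product of two conjugates of $u_i$.
\item Let $C$ be a group generated by an $l$-tuple $c$. Suppose that for each $i$, either $u_i(c)$ has infinite order or $u_i(c)=v_i(c)=1$. Then there are a group $B_0\supset C$ and a homomorphism $Q\to B_0$ sending $(X_1,\ldots,X_l)$ to $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \cite{HNN}, there is a recursive sequence of words $\Omega_i$ in two letters such that any sequence in a countable group is the sequence of values of the $\Omega_i$ at two elements of some overgroup. Take these letters to be $X_{l+1},X_{l+2}$, and put
$$Q_0=\langle X_1,\ldots,X_{l+2}\mid v_i=\Omega_{2i}u_i\Omega_{2i}^{-1}\,\Omega_{2i+1}u_i\Omega_{2i+1}^{-1}\ \text{ for all }i\rangle.$$
By \cite{Higman}, one fixed finitely presented group $U$ contains every finitely generated recursively presented group. Let $X_j\mapsto\bar X_j$ embed $Q_0$ in $U$. Define $Q$ by adjoining to $U$ the letters $X_1,\ldots,X_{l+2}$, which commute with the generators of $U$, and a letter conjugating each $\bar X_j$ to $\bar X_jX_j$. The size of this presentation depends only on $l$. In $Q$, the relations of $Q_0$ hold for the $\bar X_j$, hence for the $\bar X_jX_j$, hence for the $X_j$. This gives (a).

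For (b), the elements $e$ and $e^{-1}v_i(c)$ of $C*\langle e\rangle$ have infinite order. HNN extensions make both conjugate to $u_i(c)$ whenever the latter has infinite order. So there is a homomorphism from $Q_0$ to some $B'\supset C$ sending $(X_1,\ldots,X_l)$ to $c$. Take for $B_0$ the HNN extension of $U\times B'$ conjugating $Q_0\times1$ onto the graph of this homomorphism.
\end{proof}

\begin{definition}
Let $F\leq A\leq G$ be groups. Elements $w_1,\ldots,w_k\in G$ centralizing $F$ are {\em universal over $(A,F)$} if the following holds. For every group $B\supset A$ and all $b_1,\ldots,b_k\in B$ centralizing $F$, there is a quotient of $G$ in which $A$ embeds, and in which every relation between $A$ and the $b_j$ holds with $w_j$ in place of $b_j$.
\end{definition}

We obtain universal elements from the geometric small cancellation theorem, in the following form \cite[Theorem 5.1(iv)]{Coulon}. Let $G$ act on a $\delta$-hyperbolic length space, let $Y$ be a strongly quasi-convex subset with stabilizer $W$, and let $W_0$ be normal in $W$. Let $\Delta$ bound the diameter of the intersection of the $5\delta$-neighbourhoods of two distinct translates of $Y$. If every nontrivial element of $W_0$ has translation length at least a certain absolute constant times $\max(\delta,\Delta)$, then $W/W_0$ embeds in the quotient of $G$ by the normal closure of $W_0$.

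\begin{lemma}\label{lem:sc}
There is an absolute constant $\eta>0$ with the following property. Let $G$ act on a $\delta$-hyperbolic geodesic space with base point $o$. Let $F\leq A\leq G$, let $w_1,\ldots,w_k$ centralize $F$, and put $I_j=[o,w_jo]$. Suppose that for some positive $\varepsilon\geq\max(\delta,\diam Ao)$:
\begin{enumerate}[(a)]
\item each $I_j$ has length at least $\varepsilon/\eta$;
\item if $g\in G$ and the $10\delta$-neighbourhoods of $gI_i$ and $I_j$ meet in a set of diameter at least $\varepsilon$, then $i=j$ and $g\in F$.
\end{enumerate}
Then $w_1,\ldots,w_k$ are universal over $(A,F)$.
\end{lemma}
\begin{proof}
All implied constants are absolute. Let $W$ be obtained from $A$ by adjoining $k$ stable letters centralizing $F$, and map it to $G$ using the $w_j$. A reduced path in the Bass--Serre tree of $W$ gives a chain of translates of the $I_j$, with consecutive endpoints at distance $O(\varepsilon)$. Consecutive segments have Gromov product $O(\varepsilon)$, since otherwise (b) would identify the corresponding edges of the tree.

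For small $\eta$, the usual broken geodesic lemma now applies. Each chain is $O(\varepsilon)$-close to a geodesic, and each of its segments contributes at least $\varepsilon/(2\eta)$ to the length of that geodesic. Thus $W$ embeds in $G$, and $Y_0=\bigcup_jWI_j$ is $O(\varepsilon)$-quasi-convex. Regard the space as $\varepsilon$-hyperbolic, and let $Y$ be a strongly quasi-convex $O(\varepsilon)$-neighbourhood of $Y_0$.

Suppose that $Y$ and $gY$ overlap along a length that is a large constant times $\varepsilon$. For small $\eta$, a stretch of this length meets at most two segments of each chain. Hence some segment of $Y_0$ and some segment of $gY_0$ overlap as in (b), and $g\in W$. So $W$ is the stabilizer of $Y$, and $\Delta=O(\varepsilon)$.

Given $B$ and the $b_j$, let $W_0$ be the kernel of $W\to B$. It meets $A$ trivially, so it acts freely on the tree. Its nontrivial elements therefore have translation length at least $\varepsilon/(2\eta)$. For small $\eta$ the small cancellation theorem applies.
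\end{proof}

\section{The group $\Cr_n(\K)$}\label{sec:Cr}
Fix an integer $N\geq3$ and a primitive $N$-th root of unity $\zeta$, and put
$$\sigma=(\zeta^{-1}x,\zeta y,z).$$
Let $H$ be the group generated by the elementary automorphisms over $\overline\IQ$ that commute with $\sigma$. Let $A$ consist of the elements of $\EA_n(\K)$ of the form
$$\big(F_1(x,y),F_2(x,y),cz+P(x,y)\big).$$
This section is devoted to the following theorem.

\begin{theorem}\label{thm:universal}
Some $w\in H$ is universal over $(A,\langle\sigma\rangle)$ in $\Cr_n(\K)$.
\end{theorem}

We need two inequalities for degrees. Write a rational map $f:\A^n\dashrightarrow\A^l$ as $(F_1/F_0,\ldots,F_l/F_0)$ with coprime polynomials $F_i$, and let $\deg f=\max\deg F_i$. The $F_i$ do not depend on the choice of polynomial coordinates on the source, although their degrees do.

A {\em moving curve} is a dominant rational map $\gamma:\A^1\times V\dashrightarrow\A^n$, where $V$ is a variety, that is nonconstant along $\A^1$. Let $\gamma(f)$ be the degree of $f\circ\gamma(\cdot,v):\IP^1\to\IP^l$ for general $v\in V$. For $\psi\in\Cr_n(\K)$, the preimages of lines under $\psi$ form a moving curve $\gamma_\psi$, and $\gamma_\psi(f)=\deg(f\psi^{-1})$.

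\begin{lemma}\label{lem:siu}
Let $(s,b)=(s,b_1,\ldots,b_{n-1})$ be polynomial coordinates. In these coordinates, let $a=\deg f$ and $e=\max\deg_sF_i$. Then every moving curve satisfies
$$\gamma(f)\geq2^{1-n}e\,\gamma(s)-a\,\gamma(b).$$
\end{lemma}
\begin{proof}
We may assume $e>0$. Take a smooth projective model on which $f$, $s$ and $b$ are morphisms, and let $\mathcal F,\mathcal S,\mathcal B$ be the pullbacks of the hyperplane classes. They are nef, and
$$\mathcal S^2=0,\qquad\mathcal B^n=0,\qquad\mathcal S\cdot\mathcal B^{n-1}=1,\qquad\mathcal F\cdot\mathcal B^{n-1}=e.$$
Also $a\mathcal S+a\mathcal B-\mathcal F$ is effective. So $\mathcal G=\mathcal F+a\mathcal B$ satisfies $\mathcal G^n\geq nea^{n-1}$ and $\mathcal G^{n-1}\cdot\mathcal S\leq(2a)^{n-1}$.

Siu's inequality \cite[Theorem 2.2.15]{Laz} says that a difference $\mathcal G-\mathcal G'$ of nef classes is big if $\mathcal G^n>n\,\mathcal G^{n-1}\cdot\mathcal G'$. Hence $\mathcal G-c\mathcal S$ is big for rational $0\leq c<2^{1-n}e$. Now intersect with a general member of $\gamma$.
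\end{proof}

\begin{lemma}\label{lem:fermat}
With $b$ as above, let $P_0=\sum b_j^D$. Then $2\gamma(P_0)\geq(D-2n)\gamma(b)$.
\end{lemma}
\begin{proof}
Pull back to $\K(V)(u)$, where $u$ is the coordinate on $\A^1$. Expand differential forms in terms of $du$ and a basis of $\Omega_{\K(V)/\K}$. At a geometric point of $\IP^1_{\K(V)}$, let the order of a form be the least order of its coefficients. The orders of a nonzero form have sum at most zero. Moreover, $d$ preserves regularity and at most doubles the order of a pole.

Put $\beta=db_1\wedge\cdots\wedge db_{n-1}\neq0$. At a given point, let $i$ be the largest pole order of the $b_j$ and $i'$ the pole order of $P_0$, both taken nonnegative. The identities
$$Db_j^{D-1}\beta=\pm\,dP_0\wedge\bigwedge_{l\neq j}db_l$$
give $(D-1)i\leq2i'+2(n-2)i+\ord\beta$ if $i>0$. The same inequality holds if $i=0$, since $\beta$ is then regular. Sum over all points.
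\end{proof}

Let $D$ be a large multiple of $N$, and define
\begin{align*}
\mu&=(x_1,\,x_2,\,x_3-x_1^{3N+1}x_2,\,\ldots,\,x_n-x_1^{nN+1}x_2),\\
h_1&=\Big(x_1+x_2^{N-1}\textstyle\sum_{j\neq1}x_j^D,\,x_2,\ldots,x_n\Big),\\
h_2&=\mu^{-1}\Big(x_1,\,x_2+x_1^{N-1}\textstyle\sum_{j\neq2}x_j^D,\,x_3,\ldots,x_n\Big)\mu.
\end{align*}
These lie in $H$, as does $h=h_2h_1$. Define coordinate systems $\chi_k$, for $k\in\IZ$, by $\chi_{2j}=h^j$ and $\chi_{2j+1}=h_1h^j$. After the same bounded change of coordinates (a permutation, preceded by $\mu$ if $k$ is odd), the systems $\chi_k$ and $\chi_{k+1}$ become
$$(s_k,b_k)\quad\text{and}\quad(s_k+P(b_k),b_k),\qquad\text{where }P(b)=b_1^{N-1}\textstyle\sum_jb_j^D.$$
For a nonconstant rational map $f$ and a moving curve $\gamma$, put
$$a_k=\deg(f\chi_k^{-1}),\qquad e_k=\max_i\deg_{s_k}F_i,\qquad m_k=\gamma(\chi_k),\qquad\beta_k=\gamma(b_k).$$
Until $D$ is fixed, the constants implied by $\lesssim$ depend only on $n$ and $N$.

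\begin{lemma}\label{lem:recursion}
For large $D$ we have
$$a_k\lesssim e_{k-1}+e_k,\quad De_k\lesssim a_k+a_{k+1},\quad m_k\lesssim\beta_{k-1}+\beta_k,\quad D\beta_k\lesssim m_k+m_{k+1}.$$
\end{lemma}
\begin{proof}
In the coordinates $\chi_k$, the derivations $\partial/\partial s_{k-1}$ and $\partial/\partial s_k$ are, in some order, $\partial_1$ and $\partial'=\partial_2+\sum_{i\geq3}x_1^{iN+1}\partial_i$. Let a polynomial $F$ have degrees $e$ and $e'$ with respect to them. For $c\in\K$, let $\partial'_c$ be $\partial'$ with $x_1$ replaced by $c$.

We have $\partial'_c=\partial'-(x_1-c)\partial''$, where $\partial''$ is a derivation commuting with $\partial'$ and with $x_1$. So $(\partial'_c)^{e+e'+1}F$ is divisible by $(x_1-c)^{e+1}$. Its degree in $x_1$ is at most $e$, so it vanishes. The $\partial'_c$ span the same space as $\partial_2,\ldots,\partial_n$, whence $\deg F\leq e+(n-1)(e+e')$. This proves the first inequality.

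For the second, extend $\deg$ to an algebraic closure of $\K(b_k)$, and let $r_1,\ldots,r_e$ be the roots of $F$ as a polynomial in $s_k$. By Gauss's lemma, $\sum\max(0,\deg r_j)$ is at most the degree of $F$ in the coordinates $(s_k,b_k)$. The same holds for the roots $r_j+P$ in the coordinates $(s_k+P,b_k)$. For each $j$, one of $r_j$ and $r_j+P$ has degree at least $D$.

The third inequality holds because each component of $\chi_k$ occurs in $b_{k-1}$ or $b_k$. The fourth follows from Lemma \ref{lem:fermat}, since
$$\gamma(P_0(b_k))-(N-1)\beta_k\leq\gamma(P(b_k))\leq\gamma(s_k)+\gamma(s_k+P(b_k)).\qedhere$$
\end{proof}

Consequently $Da_k\lesssim a_{k-1}+2a_k+a_{k+1}$, and likewise for $m_k$. Choose an index $p=p(f)$ minimizing the positive integers $a_k$, and an index $q=q(\gamma)$ minimizing the $m_k$. By induction, for large $D$ both sequences are monotone on either side of their minimum, and
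\begin{equation}\label{eq:growth}
a_k\geq\Gamma^{|k-p|-1},\qquad m_k\geq\Gamma^{|k-q|-1},\qquad\text{for some }\Gamma\gtrsim D.
\end{equation}

\begin{lemma}\label{lem:product}
For large $D$, if $k$ lies strictly between $p(f)$ and $q(\gamma)$, then $\gamma(f)\gtrsim a_km_k$.
\end{lemma}
\begin{proof}
By symmetry assume $p<k<q$. Since $a_{k-1}\leq a_k$, Lemma \ref{lem:recursion} gives $e_{k-1}\lesssim a_k/D$, and hence $e_k\gtrsim a_k$. Since $m_{k+1}\leq m_k$, it gives $\beta_k\lesssim m_k/D$, and hence $\gamma(s_k)\gtrsim m_k$. Apply Lemma \ref{lem:siu}.
\end{proof}

For $\psi\in\Cr_n(\K)$ we have $\gamma_\psi(\psi)=1$. So \eqref{eq:growth} and Lemma \ref{lem:product} force $|p(\psi)-q(\gamma_\psi)|\leq2$ for large $D$. We now fix such a $D$, with $\Gamma>1$. The formula
$$d(\phi,\psi)=\log\deg(\phi\psi^{-1})+\log\deg(\psi\phi^{-1})$$
defines a right-invariant pseudometric on $\Cr_n(\K)$. Two applications of Lemma \ref{lem:product} give
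\begin{equation}\label{eq:bottleneck}
d(\phi,\psi)\geq d(\phi,\chi_k)+d(\chi_k,\psi)-O(1)\qquad\text{if }p(\phi)+3\leq k\leq p(\psi)-3.
\end{equation}

In particular, $d(1,h^j)$ is unbounded and additive in $j\geq0$ up to a bounded error. So $d(h^i,h^j)=\lambda|i-j|+O(1)$ for some $\lambda>0$. Put $\pi\phi=h^{\lfloor p(\phi)/2\rfloor}$. By \eqref{eq:bottleneck} and the triangle inequality, there is $\kappa$ such that
\begin{align}
d(\phi,u)&\geq d(\phi,\pi\phi)+d(\pi\phi,u)-\kappa&&\text{for }u\in\langle h\rangle,\label{eq:p1}\\
d(\phi,\psi)&\geq d(\phi,\pi\phi)+d(\pi\phi,\pi\psi)+d(\pi\psi,\psi)-\kappa&&\text{if }d(\pi\phi,\pi\psi)\geq\kappa.\label{eq:p2}
\end{align}
By \eqref{eq:p1}, $\pi$ is boundedly close to the nearest point projection to $\langle h\rangle$. After increasing $\kappa$, we may use the latter instead.

\begin{lemma}\label{lem:finite}
For each $R$ there is $J$ such that only finitely many $f\in\Cr_n(\K)$ satisfy $d(h^jf,h^j)\leq R$ for all $|j|\leq J$.
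\end{lemma}
\begin{proof}
The hypersurface of poles of $f$ in $\A^n$ is also that of $h^jf$. Its reduced equation thus has bounded degree in all the coordinates $\chi_{2j}$ with $|j|\leq J$. For large $J$, \eqref{eq:growth} shows that this equation is constant. The same applies to $f^{-1}$, so $f$ is a polynomial automorphism.

The conditions $\deg(h^jf^{\pm1}h^{-j})\leq e^R$ are closed on the variety of pairs $(f,f^{-1})$ of bounded degree. By Noetherianity, finitely many of them imply all the others. Suppose that the set they define is infinite. Differentiating along a curve in it gives a nonzero polynomial vector field whose images under the $h^j$ have bounded degree. These images span a finite-dimensional space, which contains an eigenvector $\xi$ of $h$. Since $h$ is tangent to the identity at the origin, comparing lowest order terms shows that $\xi$ commutes with $h$.

We claim that $\xi$ is a locally finite derivation. Let $F$ be a polynomial, and suppose that $F'=\xi^iF$ is nonconstant, say with $p(F')\leq0$; the other case is symmetric. The field $\xi$ has the same expression in all the coordinates $\chi_{2j}$. So Lemma \ref{lem:product}, applied to $\gamma_{h^j}$ and $k=2$, gives for large $j$
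$$a_2(F')\deg(h^{1-j})\lesssim a_{2j}(F')\leq\deg F\cdot\deg(h^{-j})+i\deg\xi.$$
Letting $j\to\infty$ bounds $\deg F'$ independently of $i$, proving the claim.

The nilpotent and semisimple parts of $\xi$ commute with $h$. If the former is nonzero, it gives a $\mathbb G_a$-action. Otherwise the eigenvalues of $\xi$ grade the polynomial ring by a finitely generated subgroup of $\K$, and a surjection of this subgroup onto $\IZ$ gives a $\mathbb G_m$-action. In either case we obtain a nontrivial action commuting with $h$. Its orbits form a moving curve for which $m_{2j}$ is independent of $j$, contradicting \eqref{eq:growth}.
\end{proof}

\begin{theorem}\label{thm:lox}
The group $\Cr_n(\K)$ acts acylindrically on a hyperbolic Cayley graph on which $h$ is loxodromic.
\end{theorem}
\begin{proof}
Let $E$ be the group of those $f$ with $f^{-1}h^lf=h^{\pm l}$ for some $l\geq1$.

\begin{claim}
The index of $\langle h\rangle$ in $E$ is finite, and $\diam\pi(\langle h\rangle f)$ is uniformly bounded for $f\notin E$.
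\end{claim}
\begin{proof}[Proof of claim]
Suppose that $\phi,\psi\in\langle h\rangle f$ have distant projections. By \eqref{eq:p2}, each $u\in\langle h\rangle$ between these projections satisfies $d(\phi,u)+d(u,\psi)\leq d(\phi,\psi)+O(1)$. By \eqref{eq:p1}, applied to the line $\langle h\rangle f$, such a $u$ is boundedly close to that line. So after multiplying $f$ on both sides by powers of $h$, we have
\begin{equation}\label{eq:parallel}
d(h^j,h^{\iota j}f)\leq R\qquad\text{for }|j|\leq2J.
\end{equation}
Here $\iota=\pm1$, the constant $R$ is independent of $f$, and $J$ grows with $d(\pi\phi,\pi\psi)$.

The elements $f_i=f^{-1}h^{-\iota i}fh^i$ then satisfy $d(h^jf_i,h^j)\leq2R$ for $|i|,|j|\leq J$. If $J$ is large enough, two of them coincide by Lemma \ref{lem:finite}, and so $f\in E$.

If $f$ commutes with a nontrivial power of $h$, the same argument gives \eqref{eq:parallel} for all $j$, with $\iota=1$. By Lemma \ref{lem:finite}, such elements lie in finitely many double cosets of $\langle h\rangle$, and each of these is a finite union of cosets. These elements form a subgroup of index at most two in $E$.
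\end{proof}

Thus \eqref{eq:p1} and \eqref{eq:p2} hold for each coset $Y=Ef$ and its nearest point projection $\pi_Y$, with a larger $\kappa$. We check the axioms of \cite[Theorem A]{BBF} for these cosets. The claim says that projections between distinct cosets are uniformly bounded, which is (P0).

If $\pi_Y\phi$ is far from $\pi_Y(Y')$, then \eqref{eq:p2} gives $d(\phi,Y')\geq d(\phi,Y)+1$. This cannot also hold with $Y$ and $Y'$ exchanged, which gives (P1).

For (P2), fix $\phi$ and $\psi$, and consider the cosets $Y$ on which they have very distant projections. Let $Y$ and $Y'$ be two of these. If $\pi_Y\phi$ were near $\pi_Y(Y')$ and $\pi_{Y'}\phi$ near $\pi_{Y'}(Y)$, then $\psi$ would violate the previous paragraph. So $d(\phi,Y)$ and $d(\phi,Y')$ differ by at least $1$. Both are at most $d(\phi,\psi)$, so there are finitely many such cosets.

Give each coset the structure of a Cayley graph of $E$. By \cite[Theorems A and B]{BBF}, the group $\Cr_n(\K)$ acts on a hyperbolic space containing isometric copies of these graphs, with uniformly bounded nearest point projections between them. So $h$ is loxodromic. An element that moves two sufficiently distant points of $E$ by a bounded amount must preserve $E$, which acts properly on itself. Hence $h$ is weakly properly discontinuous, and \cite[Theorem 1.4]{Osin} provides the required Cayley graph.
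\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
Use the action of Theorem \ref{thm:lox}, with base point $o$. The group $A$ has an infinite abelian normal subgroup $\epsilon(\K)$ and is not virtually cyclic. It therefore has bounded orbits, by \cite[Theorem 1.1 and Corollary 1.5]{Osin}. The group $H$ contains $h$ and is not virtually cyclic, so it is non-elementary.

Let $F$ be a finite group normalized by $H$. As $H$ is generated by divisible groups, it centralizes $F$. So each $f\in F$ preserves every $\sigma$-invariant vector field $P\partial_i$ with $P$ a monomial not involving $x_i$. Taking ratios shows that $f$ fixes each $x_j^N$, so $f$ is diagonal. The fields $\partial_j$ for $j\geq3$ and $x_1^{N-1}\partial_2$ then show that $f\in\langle\sigma\rangle$.

By \cite[Lemmas 5.5 and 5.6]{Hull}, it follows that $H$ contains a loxodromic element $g$ whose maximal virtually cyclic overgroup is $E(g)=\langle g\rangle\times\langle\sigma\rangle$. Translates of the quasi-axis of $g$ by distinct cosets of $E(g)$ have uniformly bounded overlap \cite[Section 6.1]{DGO}. Choose $c\in H\setminus E(g)$, and put
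$$w=g^{n_1}c\,g^{n_2}c\cdots g^{n_l}c,\qquad n_i=(l+i)L,$$
with $l$ and $L$ large. Let $w_{(i)}$ be the prefix preceding $g^{n_i}$, and let $J_i=w_{(i)}[o,g^{n_i}o]$.

Consecutive cosets $w_{(i)}E(g)$ are distinct. So $I=[o,wo]$ follows $J_1,\ldots,J_l$ in order, and it follows the $i$-th translated axis exactly along $J_i$. The errors here are bounded independently of $l$ and $L$. Let $\varepsilon$ be ten times the greatest length of a $J_i$.

Suppose that $fI$ and $I$ overlap as in Lemma \ref{lem:sc}(b). The middle of the overlap contains two consecutive segments $fJ_i$ and $fJ_{i+1}$. The first has a long overlap with some $J_{i'}$, so $fw_{(i)}E(g)=w_{(i')}E(g)$. The two segments then have the same endpoints up to a bounded error, and comparing lengths gives $i=i'$ for large $L$. The same applies to $i+1$. Thus $f$ fixes two distinct cosets, so it has finite order. It therefore lies in $w_{(i)}\langle\sigma\rangle w_{(i)}^{-1}=\langle\sigma\rangle$.

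This verifies (b). Condition (a) holds for large $l$, and $\varepsilon\geq\max(\delta,\diam Ao)$ for large $L$. Lemma \ref{lem:sc} completes the proof.
\end{proof}

\section{Main Results}\label{sec:main}
We now prove Theorem \ref{thm:intro}. The substance is contained in the following statement.

\begin{theorem}\label{thm:main}
Let $Z\subset\K^r$ be enumerable over $\IQ$. There is a tame family $\phi$ such that $\phi_t$ normally generates $\EA_n(\K)$ for $t\in Z$, while for $t\notin Z$ its normal closure in $\Cr_n(\K)$ contains no nontrivial element $\epsilon(P)$.
\end{theorem}
\begin{proof}
The family is defined in \eqref{eq:relator} below. The two assertions are Theorems \ref{thm:collapse} and \ref{thm:survive}.
\end{proof}

Let $p$ and $q$ be given by Lemma \ref{lem:higman} for $l=r+3$, and set
$$m=p^2+p+q,\qquad N=36m.$$
These depend only on $r$. Define $\zeta$, $\sigma$, $A$ and $w$ as in Section \ref{sec:Cr}. Put $k_0=\IQ(\zeta)$ and $\rho=\sigma^{N/6}$, and note that $\zeta^{N/6}$ is a primitive sixth root of unity.

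We first express membership in $Z$ by words. Put $t_0=1$, and let $c(t)$ be the $(r+3)$-tuple consisting of
$$c_j=(x+t_jy^{N-1},y,z)\quad(0\leq j\leq r),\qquad c'=(x,y+x^{N-1},z),\qquad\epsilon(x^N).$$
These commute with $\sigma$ and with $\epsilon(\K)$, and are tangent to the identity at the origin.

\begin{lemma}\label{lem:words}
Given $f\in\IZ[t_1,\ldots,t_r]$, one can compute arbitrarily large integers $e$, and words whose value at $c(t)$ is $\epsilon\big(e!\,f(t)\,y^{(N-1)e}\big)$ for every $t$.
\end{lemma}
\begin{proof}
Conjugating $\epsilon(x^N)$ by powers of $c_0c'$ gives elements $\epsilon(P)$ with $P$ monic in $x$, of arbitrarily large degree $e$ in $x$. A commutator with $c_j$ replaces $P$ by $P(x+t_jy^{N-1},y)-P(x,y)$. After $e$ such steps we obtain $e!\,t_{j_1}\cdots t_{j_e}y^{(N-1)e}$. This gives every monomial in $t$ of degree at most $e$, and we multiply the resulting words.
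\end{proof}

Clear denominators in the polynomials defining $Z$. Let $u_i$ be the product of such words for $f_{i,1},\ldots,f_{i,l_i}$, with distinct values of $e$, and let $v_i$ be such a word for $g_i$. Then
\begin{equation}\label{eq:Z}
t\in Z\iff u_i(c(t))=1\text{ and }v_i(c(t))\neq1\text{ for some }i.
\end{equation}
Let $Q=\langle X_1,\ldots,X_p\mid R_1,\ldots,R_q\rangle$ be the group that Lemma \ref{lem:higman} associates to these pairs.

Next we construct a recoverable element that, together with $\sigma$, generates many translations. Choose $\alpha\in\overline\IQ$ of degree greater than $2m$ over $k_0$. For $0<|j|\leq m$, choose distinct multiples $d_j$ of $6$ with $0<d_j<N$. Put
$$S=\sum_{0<|j|\leq m}\alpha^jx^{d_j},\qquad v=\epsilon(S)\theta(1)\epsilon(-S).$$
The element $\theta(1)$ is $\rho$-recoverable and $\epsilon(S)$ commutes with $\rho$, so $v$ is $\rho$-recoverable.

\begin{lemma}\label{lem:translations}
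For some integer $\nu\geq1$, the group $\langle\sigma,v\rangle$ contains $\epsilon(\nu\alpha^j)$ for all $0<|j|\leq m$.
\end{lemma}
\begin{proof}
Let $\mathcal I$ be the $\IQ$-span of the $P\in\K[x]$ with $\epsilon(P)\in\langle\sigma,v\rangle$. It is stable under $P(x)\mapsto P(\zeta x)$. Conjugation by $\sigma^iv\sigma^{-i}$ shows that it is stable under the shifts $x\mapsto x-\zeta^{-i}$. Taking logarithms of these unipotent operators, it is stable under $k_0\partial$, where $\partial=d/dx$. So the largest $k_0$-subspace $\mathcal J$ of $\mathcal I$ contains $\partial\mathcal I$, and is stable under $\partial$ and under $P(x)\mapsto P(\zeta x)$.

Put $S'=S(\zeta x)-S(x)$. A direct computation gives $[v,\sigma v\sigma^{-1}]=\epsilon(P)$, where
$$P=(e^{-\partial}-1)(1-e^{-\zeta^{-1}\partial})S'.$$
This operator is $\partial^2$ times a unit of $k_0[[\partial]]$, so $\partial^3S'\in\mathcal J$. The monomials of $\partial^3S'$ are eigenvectors of $P(x)\mapsto P(\zeta x)$ with distinct eigenvalues. Hence $\alpha^jx^{d_j-3}\in\mathcal J$ for each $j$, and differentiating gives $\alpha^j\in\mathcal J$.
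\end{proof}

Choose a $k_0$-subspace $M\subset\K$ with $\K=M\oplus k_0$ that contains $\alpha^j$ for $0<|j|\leq m$. Define subgroups of $A$ by
$$\Lambda=\{\epsilon(P)\theta(c)\sigma^i:P\in M[x],\ c\in k_0,\ i\in\IZ\},\qquad F=\langle\sigma\rangle\times\epsilon(M).$$
Note that $v\in\Lambda$. Let $G$ be the HNN extension of $A$ with a stable letter $s$ centralizing $\Lambda$.

\begin{lemma}\label{lem:letters}
For every $k$, there are $k$ words in $s$, $c_0$ and $c'$ that are universal over $(A,F)$ in $G$.
\end{lemma}
\begin{proof}
For $i\geq1$ put $\kappa_i=c_0^ic'$, which centralizes $F$. We first show that if $\lambda\kappa_i=\kappa_{i'}\lambda'$ with $\lambda,\lambda'\in\Lambda$, then $i=i'$ and $\lambda\in F$. Indeed,
$$\kappa_i=\big(x+i(y+x^{N-1})^{N-1},\,y+x^{N-1},\,z\big)$$
commutes with $\sigma$. Comparing second coordinates shows that $\lambda$ and $\lambda'$ involve the same power of $\sigma$, and that the $\theta$-part of $\lambda'$ is trivial. The first coordinates then show that $i=i'$ and that the $\theta$-part of $\lambda$ is trivial. Finally, if $\epsilon(P)$ is the remaining part of $\lambda$, the third coordinates show that $P\circ\kappa_i$ does not involve $y$. So $P$ is constant.

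Take $k$ disjoint sets of $l$ positive integers. For each set, form the product of the $s\kappa_i$ over its members in increasing order. In the Bass--Serre tree of $G$, these words give positively oriented geodesics of length $l$ starting at the vertex $A$. Two consecutive edges of such a geodesic have the form $u\Lambda$ and $us\kappa_i\Lambda$, where $u$ is a prefix.

If $g\in G$ carries this pair to another, $u'\Lambda$ and $u's\kappa_{i'}\Lambda$, then $g=u'\lambda u^{-1}$ with $\lambda\in\Lambda$ and $\lambda\kappa_i\in\kappa_{i'}\Lambda$. Thus $i=i'$ and $\lambda\in F$. Hence $u=u'$ and $g=\lambda\in F$. Lemma \ref{lem:sc} applies with $\varepsilon=2$ and $l$ large.
\end{proof}

We can now write down the family. Put
$$\tau=\epsilon(\nu),\quad a=(x,\alpha^{-1}y,\alpha z),\quad v'=\epsilon(x^{N/6}),\quad v''=(x,y+x^{N/6-1},z).$$
The elements $\tau$ and $a$ commute with $\sigma$, and $a\,\epsilon(c)\,a^{-1}=\epsilon(\alpha c)$ for $c\in\K$. Conjugation by $\sigma$ acts on the one-parameter groups through $v'$ and $v''$ by $\zeta^{N/6}$. So both elements are $\sigma$-recoverable, and both commute with $\rho$ because $36$ divides $N$.

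Let $(X_1,\ldots,X_{r+3})$ stand for $c(t)$. Regard $X_{r+4},\ldots,X_p$ and further letters $Y_1,\ldots,Y_p,Y_*,V$ as {\em unknowns}. Set
$$X_j'=Y_j\tau Y_j^{-1},\qquad\tau_*=Y_*\tau Y_*^{-1}.$$
Let $\Theta_1,\ldots,\Theta_m$ be the words
$$Y_k^{-1}X_jY_k,\qquad Y_*^{-1}X_jX_j'Y_*,\qquad Y_*^{-1}R_l(X)Y_*\qquad(1\leq j,k\leq p,\ 1\leq l\leq q).$$
Define
\begin{equation}\label{eq:relator}
\begin{aligned}
\Phi_3&=V^{-1}\,(a\Theta_1a^{-1})(a^2\Theta_2a^{-2})\cdots(a^m\Theta_ma^{-m}),\\
\Phi_2&=(v'')^{-1}\,\tau_*v'\tau_*^{-1}\,\Phi_3,\\
\Phi_1&=v^{-1}\,svs^{-1}\,\Phi_2.
\end{aligned}
\end{equation}
Replace the unknowns by the words of Lemma \ref{lem:letters}, and then replace $s$ by $w$. This turns $\Phi_1$ into an element $\phi_t\in\EA_n(\K)$. The parameter enters only through the elementary automorphisms $c_j^{\pm1}$, and all other factors are defined over $\overline\IQ$. So $\phi$ is a tame family.

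\begin{theorem}\label{thm:collapse}
If $t\in Z$, then $\phi_t$ normally generates $\EA_n(\K)$.
\end{theorem}
\begin{proof}
We work in the quotient of $\EA_n(\K)$ by the normal closure of $\phi_t$. The elements $s=w$, $\tau_*$ and $\Phi_3$ commute with $\sigma$, and $\Phi_2$ commutes with $\rho$. Applying Lemma \ref{lem:split} first with $\rho$ and then with $\sigma$, we obtain
$$[s,v]=1,\qquad\tau_*v'\tau_*^{-1}=v'',\qquad\Phi_3=1.$$

By Lemma \ref{lem:translations}, $s$ commutes with $\epsilon(\nu\alpha^j)$ for $0<|j|\leq m$. Hence so do all the unknowns and all the $\Theta_i$. Fix $i$ with $1\leq i\leq m$. Then $\epsilon(\nu\alpha^i)$ commutes with $V$, and with $a^j\Theta_ja^{-j}$ for each $j\neq i$. Since $\Phi_3=1$, it also commutes with $a^i\Theta_ia^{-i}$. In other words, $\Theta_i$ commutes with $\tau$.

Thus every $X_j$ commutes with every $X_k'$, and $\tau_*$ commutes with all the $X_jX_j'$ and all the $R_l(X)$. On $\langle X_1,\ldots,X_p\rangle$, conjugation by $X_j$ agrees with conjugation by $X_jX_j'$. So the centralizer of $\tau_*$ in this group is normal, and it contains the $R_l(X)$.

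Choose $i$ as in \eqref{eq:Z}. By Lemma \ref{lem:higman}(a), this centralizer contains $v_i(c(t))$, which has the form $\epsilon(cy^e)$ with $c\neq0$ and $e\geq1$. That element also commutes with $v'$, and therefore with $v''=\tau_*v'\tau_*^{-1}$. But in $\EA_n(\K)$, the commutator $[\epsilon(cy^e),v'']$ equals $\epsilon(P)$ for some $P\neq0$. Lemma \ref{lem:elementary} now shows that the quotient is trivial.
\end{proof}

\begin{theorem}\label{thm:survive}
If $t\notin Z$, then the normal closure of $\phi_t$ in $\Cr_n(\K)$ meets $A$ trivially.
\end{theorem}
\begin{proof}
Most of the work goes into the following claim.

\begin{claim}\label{claim:solution}
There are a group $B\supset A$ and values of the unknowns in $B$, all centralizing $F$, for which $\Phi_2=1$.
\end{claim}
\begin{proof}[Proof of claim]
Let $C=\langle c(t)\rangle$ and $T=\epsilon(k_0)$. The elements of $C$ are tangent to the identity at the origin, so $A$ contains the direct product $A_0=F\times T\times C$. A nontrivial $u_i(c(t))$ has infinite order. So by \eqref{eq:Z} and Lemma \ref{lem:higman}(b), there is a group $B_0\supset C$ with elements $X_1,\ldots,X_p$, beginning with $c(t)$, that satisfy the relations of $Q$.

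The elements $X_j'=(X_j,1)$ of $B_0\times\IZ$ have infinite order. Amalgamating over cyclic groups, we embed $B_0\times\IZ$ in a group $B_1$ containing copies $T_j$ of $T$ in which $X_j'$ corresponds to $\tau$. In the direct product $B_0\times B_1$, with $X_j$ in the first factor and $X_j'$ in the second, let $\Delta$ be generated by the $X_jX_j'$. Then $\Delta\cap B_0=1$. Form
$$B_2=A*_{A_0}(F\times T\times B_0\times B_1).$$

There is an isomorphism $\langle F,v'\rangle\to\langle F,v''\rangle$ that fixes $F$ and sends $v'$ to $v''$, since both groups are the same semidirect product $\IZ[\zeta^{N/6}]\rtimes F$. Each meets $A_0$ exactly in $F$, because $A_0$ centralizes $\sigma$. The group $F\times\Delta$ also meets $A_0$ exactly in $F$. By normal forms in $B_2$,
$$\langle F,v',\Delta\rangle=\langle F,v'\rangle*_F(F\times\Delta),\qquad\langle F,v'',\Delta\rangle=\langle F,v''\rangle*_F(F\times\Delta).$$
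We may therefore adjoin a stable letter $\tau_*$ that centralizes $F\times\Delta$ and conjugates $v'$ to $v''$.

Next, amalgamate with $F\times\Delta\times T_*$ over $F\times\Delta\times\langle\tau_*\rangle$, where $T_*$ is a copy of $T$ in which $\tau_*$ corresponds to $\tau$. Finally, adjoin stable letters $Y_j$ and $Y_*$ that centralize $F$ and conjugate $T$ to $T_j$ and to $T_*$. Call the result $B$.

Every $\Theta_i$ centralizes $F$. It also centralizes $T$, since $X_j$ centralizes $T_k$, the group $\Delta$ centralizes $T_*$, and $R_l(X)=1$. So $\Theta_i$ centralizes $\langle\sigma\rangle\times\epsilon(\K)$. This group is normalized by $a$. Thus $V=\prod_i a^i\Theta_ia^{-i}$ centralizes $F$. With this value of $V$ we have $\Phi_3=1$, and hence $\Phi_2=1$.
\end{proof}

By Claim \ref{claim:solution} and Lemma \ref{lem:letters}, there is a quotient $\bar G$ of $G$ in which $A$ embeds and $\Phi_2=1$. In $\bar G$ the letter $s$ commutes with $v$ and $\sigma$, since both lie in $\Lambda$. So $\Phi_1=1$ in $\bar G$. Now apply Theorem \ref{thm:universal} to the group $\bar G\supset A$ and its element $s$. We obtain a quotient of $\Cr_n(\K)$ in which $A$ embeds and $\phi_t=1$.
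\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
Let $\phi$ be a family over $L$. For given $l$ and $e$, consider the set of $t$ such that $\epsilon(1)$ is a product of $l$ conjugates of $\phi_t^{\pm1}$, by special automorphisms of degree at most $e$ with inverses of degree at most $e$. This set is the projection of an explicit algebraic set over $L$. By elimination of quantifiers it is constructible, and can be computed from $l$ and $e$. By Lemma \ref{lem:elementary}, the locus of $\phi$ is the union of these sets, so it is enumerable.

Conversely, let $Z$ be enumerable over $L=\IQ(\vartheta)$. Replacing $\vartheta$ by an additional parameter exhibits $Z$ as a slice of a subset of $\K^{r+1}$ that is enumerable over $\IQ$. Apply Theorem \ref{thm:main} to that subset, and specialize the additional parameter to $\vartheta$. This gives (i). For $t\notin Z$, the normal closure of $\phi_t$ meets the simple group $\PGL_{n+1}(\K)$ in a normal subgroup that omits $\epsilon(1)$. This gives (ii). Together they show that the locus is $Z$.
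\end{proof}

\begin{example}
Take $\K=\IC$ and $r=1$. Each of the following is the locus of a tame family: the empty set, the prime numbers, the rational numbers, the roots of unity, and the algebraic numbers. On the other hand, a locus that contains one transcendental number is cofinite.
\end{example}

Theorem \ref{thm:main} uses the third coordinate in an essential way, to make the parameters commute with the translations $\epsilon(\K)$. So our argument does not answer the following.

\begin{question}
Is every enumerable set the locus of a family in $\SA_2$?
\end{question}

\end{document}
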